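\documentclass[a4paper,oneside]{amsart}
\usepackage{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[linktocpage=true]{hyperref}

\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Pos}{Pos}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Bun}{Bun}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\E}{\mathcal E}
\newcommand{\F}{\mathcal F}
\newcommand{\K}{\mathcal K}
\newcommand{\U}{\mathcal U}
\newcommand{\W}{\mathcal W}
\newcommand{\X}{\mathcal X}
\newcommand{\Y}{\mathcal Y}
\newcommand{\mf}{\mathfrak}
\newcommand{\bs}{\setminus}
\newcommand{\sm}[1]{\left(\begin{smallmatrix}#1\end{smallmatrix}\right)}

\theoremstyle{plain}
\newtheorem{teo}{Theorem}[section]
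\newtheorem{prop}[teo]{Proposition}
\newtheorem{lem}[teo]{Lemma}
\theoremstyle{definition}
\newtheorem{df}[teo]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[teo]{Remark}

\begin{document}

\title[Partial abelianization along geodesic laminations]{Partial abelianization along geodesic laminations and positive local systems on closed surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Framed local systems, spectral networks, abelianization, geodesic laminations, positivity, Cayley components}

\begin{abstract}
C.~Kineider and E.~Rogozinnikov abelianized framed $\GL_2(A)$-local systems along an ideal triangulation of a punctured surface, and used this to find the topology of their moduli spaces. We extend partial abelianization to every maximal geodesic lamination, in particular to closed surfaces, and to every group with a self-opposite parabolic subgroup. For a closed surface and any $\Theta$-positive structure, we obtain an explicit model for the moduli space of positive local systems. As a consequence, every $\Theta$-positive representation lies in a Cayley component. This was conjectured by S.~Bradlow, B.~Collier, O.~Garc\'ia-Prada, P.~Gothen and A.~Oliveira, and was open for the quaternionic real forms of $F_4$, $E_6$, $E_7$ and $E_8$.
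\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Abelianization by spectral networks, due to D.~Gaiotto, G.~W.~Moore and A.~Neitzke \cite{GMN}, trades a local system on a surface for a simpler one on a ramified covering. C.~Kineider and E.~Rogozinnikov \cite{KR} carried it out for $\GL_2(A)$, with $A$ a non-commutative ring, on a punctured surface with an ideal triangulation. They identified the transverse framed local systems with $A^\times$-local systems on a double covering, and deduced the homeomorphism type of the space of maximal framed $\Sp_2(A,\sigma)$-local systems. Similar descriptions are known for $\GL_n$ over a skew field \cite{GK}, and for semisimple groups and their $\Theta$-positive local systems \cite{GRW}. All of these results require punctures.

In this paper we remove that requirement. We replace the triangulation by an arbitrary maximal geodesic lamination, and we use the resulting abelianization to describe positive local systems on closed surfaces. Our results are as follows.

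Let $S$ be an oriented hyperbolic surface of finite area, closed or punctured, and let $\lambda$ be a maximal geodesic lamination on $S$. Let $G$ be a real algebraic group with a self-opposite parabolic subgroup $P^+=LU^+$. We do not assume $G$ reductive, so $\GL_n(A)$ is allowed for every finite dimensional $\R$-algebra $A$; see Section~\ref{sec:groups}. A \emph{$\lambda$-framing} of a $G$-local system assigns a transverse pair of flags to each leaf. A \emph{spectral datum} consists of an equivariant $L$-local system on a double covering $\Sigma\to S$ and one unipotent parameter for each complementary triangle. Either object is called \emph{contracting} if its bundle with fiber $\mathrm{Lie}(U^+)$ is uniformly contracted along the leaves. This condition is empty for an ideal triangulation, and it holds for every $\lambda$ if the local system is Anosov.

\begin{teo}\label{A}
Partial abelianization is a homeomorphism from the moduli space of contracting $\lambda$-framed $G$-local systems on $S$ to the moduli space of contracting spectral data.
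\end{teo}

For an ideal triangulation and $G=\GL_2(A)$, this is the correspondence of \cite{KR} (for finite dimensional $A$ and surfaces without boundary). In the remaining statements $S$ is closed of genus $g\geq2$ and $n=4g-4$. Then $\Sigma$ is closed of genus $4g-3$, and a contracting framing is unique if it exists.

\begin{teo}\label{B}
Let $A$ be a finite dimensional unital associative $\R$-algebra. The moduli space of contracting $\lambda$-framed $\GL_2(A)$-local systems on $S$ is homeomorphic to an open subset of $\Hom(\pi_1(\Sigma),A^\times)/A^\times$. If $\lambda$ has finitely many leaves, it is homeomorphic to this whole space.
\end{teo}

Suppose now that $G$ is reductive and has a $\Theta$-positive structure in the sense of O.~Guichard and A.~Wienhard \cite{GW}. Let $N\subset U^+$ be the positive semigroup, $L_0$ its normalizer in $L$, and $\Pos(S,G)$ the moduli space of positive $G$-local systems. For $u\in N$, let $\mu(u)$ be the middle factor in the Bruhat decomposition $u\in U^-\mu(u)U^-$.

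\begin{teo}\label{C}
The space $\Pos(S,G)$ is homeomorphic to
$$\Bigl\{(a_i,b_i,u_j)\in L_0^{2g}\times N^{n}\Bigm| \prod_{i=1}^g[a_i,b_i]=\mu(u_1)\cdots\mu(u_n)\Bigr\}\Big/L_0,$$
where $L_0$ acts by conjugation. In particular, let $(A,\sigma)$ be a product of matrix algebras over $\R$, $\CC$ or $\mathbb H$ with the conjugate transpose. Then the moduli space of maximal $\Sp_2(A,\sigma)$-local systems on $S$ is homeomorphic to
$$\Bigl\{(a_i,b_i,s_j)\in (A^\times)^{2g}\times (A^\sigma_+)^{n}\Bigm| \prod_{i=1}^g[a_i,b_i]=s_1s_2^{-1}\cdots s_{n-1}s_n^{-1}\Bigr\}\Big/A^\times,$$
where $A^\times$ acts by conjugation on the $a_i,b_i$ and by congruence on the $s_j$.
\end{teo}

For $G$ simple, we show in Theorem~\ref{split} that this model is the product of a vector space and a space of actions of an orbifold group on the symmetric space of the semisimple part of $L_0$, in which the cone points act by point reflections. This is a topological counterpart of the Cayley correspondence of S.~Bradlow, B.~Collier, O.~Garc\'ia-Prada, P.~Gothen and A.~Oliveira \cite{BCGGO}.

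Using Higgs bundles, those authors constructed a union $\mathcal P_e(G)$ of components of the character variety, the \emph{Cayley components}. They conjectured that a representation is $\Theta$-positive if and only if it lies in one of them \cite[Conjecture~(1)]{BCGGO}. Cayley components do consist of positive representations \cite[Theorem~7.1]{GLW}. The converse is known for split groups \cite{FG}, for Hermitian groups of tube type \cite{BIW,BGR} and for $\SO(p,q)$ \cite{ABCGGO,BP}. The general statement is still recorded as an expectation in \cite{CTW}. We settle the remaining family.

\begin{teo}\label{D}
Let $G$ be the quaternionic real form of a complex simple group of type $F_4$, $E_6$, $E_7$ or $E_8$, with its exceptional positive structure. Then $\Pos(S,G)=\mathcal P_e(G)$. Hence the conjecture holds for all four families of positive structures. Moreover, $\Pos(S,E_{8(-24)})$ is connected.
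\end{teo}

The connectedness of $\mathcal P_e(E_{8(-24)})$ was also expected; see \cite{Bra}.

Several parts of the method come from earlier work. The infinite products that we use are the slithering maps of F.~Bonahon and G.~Dreyer \cite{Bon,BD}. They parametrized pleated surfaces and Hitchin components in this way, and their work was extended to $\mathrm{PGL}_d(\CC)$ in \cite{MMMZ}. A.~Fenyes \cite{Fen} interpreted such products as an abelianization for $\SL_2$. In all these cases $L$ is abelian. For general parabolic subgroups, M.~Pfeil \cite{Pfe} used similar products to deform Anosov representations, and contraction along a lamination was studied by T.~Wang \cite{Wan}. T.~Strubel \cite{Str} gave Fenchel--Nielsen coordinates for maximal representations into $\Sp_{2k}(\R)$. We encode spectral networks by Stokes factors as in \cite{HN,IM}. Higgs bundles enter only in the proof of Theorem~\ref{D}, through the equivariant method of \cite{ALS}.

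\subsection*{Structure of the paper:}
Section~\ref{sec:top} attaches a ramified covering and a spectral network to a lamination. Section~\ref{sec:ab} constructs the abelianization and its inverse, and proves Theorems~\ref{A} and~\ref{B}. Section~\ref{sec:pos} characterizes positive local systems by their spectral data and proves Theorem~\ref{C}. Section~\ref{sec:cay} compares the result with the Cayley correspondence and proves Theorem~\ref{D}.

\section{Topological and combinatorial data}\label{sec:top}

\subsection{Laminated surface}

Let $S$ be a connected, oriented, complete hyperbolic surface of finite area without boundary, and let $\Gamma=\pi_1(S)$. A tilde denotes the lift to the universal covering $\tilde S$. Let $\lambda$ be a maximal geodesic lamination. Its complement consists of $n=-2\chi(S)$ ideal triangles, and it meets every transverse arc in a set of length zero. Only finitely many half-leaves go out of the cusps. Let $S_0\subset S$ be the complement of cusp neighborhoods so small that a leaf entering one of them goes straight to the cusp. If $S$ is closed, then $S_0=S$.

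We write $\Lambda$ for the space of oriented leaves of $\tilde\lambda$, and $\bar\ell$ for the leaf $\ell$ with the opposite orientation.

\subsection{Spectral network and ramified covering}

Let $B$ be the set of centers of the triangles. The \emph{spectral network} $\W$ is the union of the $3n$ geodesic \emph{rays} that join the center of a triangle to its vertices. The rays cut each triangle into three \emph{sectors}, each adjacent to one side. For $x\notin\tilde\W$, let $\ell(x)$ be the leaf nearest to $x$. It is the leaf through $x$, or the side of the sector containing $x$, and it depends continuously on $x$.

Call an open round disk $\Delta\subset\tilde S\bs\tilde B$ \emph{small} in either of two cases: it lies in a triangle and meets at most one ray, or it is centered on $\tilde\lambda$ and its radius is below a fixed small constant. A small disk meets at most one ray of each triangle. The rays cut it along pairwise disjoint chords, and the leaves $\ell(x)$, $x\in\Delta$, can be oriented coherently. Across a ray, coherence means that both sides point towards their common vertex or both point away from it.

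The two coherent orientations define a double covering of $S\bs B$, with non-trivial monodromy around each point of $B$. We complete it to a ramified covering $\Sigma\to S$, and also write $B$ for the set of ramification points. If $S$ is closed of genus $g$, then $\Sigma$ has genus $4g-3$.

If a ray $w$ meets $\Delta$, its \emph{depth} $r_w$ is the length of $w$ from the center to $\Delta$. The following lemma goes back to \cite{Bon}. Here and below, $C$ and $c$ denote positive constants that may change from line to line.

\begin{lem}\label{count}
Let $\Delta$ be a small disk. There is $C$ such that for all $R\geq 0$:
\begin{enumerate}
\item at most $C$ rays meet $\Delta$ with $r_w\in[R,R+1]$;
\item if $x,y\in\Delta\bs\tilde\W$ and no ray of depth at most $R$ crosses $[x,y]$, then $\ell(x)$ and $\ell(y)$ have $Ce^{-R}$-close unit tangent vectors at bounded distance from $\Delta$.
\end{enumerate}
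\end{lem}

\begin{proof}
There are finitely many $\Gamma$-orbits of rays, and a segment of length one meets a bounded number of translates of $\Delta$. This gives (1).

For (2), we may assume that $\Delta$ is centered on $\tilde\lambda$. Fix a compact transverse arc that crosses all leaves $\ell(x)$, $x\in\Delta$. Up to a set of length zero, its part between $\ell(x)$ and $\ell(y)$ is covered by the triangles separating these leaves. Each such triangle has a ray $w$ crossing $[x,y]$, and it meets the arc in a segment of length at most $Ce^{-r_w}$. By (1), the total length is at most $Ce^{-R}$. Disjoint geodesics that pass this close to each other have directions that are comparably close.
\end{proof}

\subsection{Infinite products}

Let $G$ be a closed subgroup of some $\GL_d(\R)$. A family $(s_w)$ in $G$, indexed by the rays meeting a small disk $\Delta$, is \emph{summable} if $\sum\|s_w-1\|<\infty$. For $x,y\in\Delta\bs\tilde\W$ put
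$$\Pi_s(x,y)=\prod s_w^{\pm1}.$$
The product runs over the rays crossing $[x,y]$, written from left to right as one goes from $x$ to $y$. The exponent is $+1$ when $w$ is crossed clockwise around its center, that is, from left to right when looking outward. We write $\Pi'_s(y,x)$ for the product of the same factors in the opposite order.

\begin{lem}\label{prod}
Let $(s_w)$ be summable.
\begin{enumerate}
\item The finite subproducts converge, $\Pi_s(x,y)\Pi_s(y,z)=\Pi_s(x,z)$, and $\Pi_s$ is continuous on $(\Delta\bs\tilde\W)^2$. The analogous statements hold for $\Pi'_s$.
\item Let $p\colon\Delta\bs\tilde\W\to G$ satisfy $p(y)=p(x)\Pi_s(x,y)$. Put $S_w=ps_wp^{-1}$, where $p$ is evaluated in either sector adjacent to $w$. Then $(S_w)$ is summable and $p(y)=\Pi'_S(y,x)p(x)$. Conversely, the second formula for a summable family $(S_w)$ implies the first one with $s_w=p^{-1}S_wp$.
\end{enumerate}
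\end{lem}

\begin{proof}
We use an elementary estimate. If factors $h_i$ with $\sum\|h_i-1\|\leq\epsilon\leq1$ are inserted into a subproduct of a summable family, the product changes by at most $C\epsilon$. This gives convergence, and also
$$\|\Pi_s(x,y)-1\|\leq C\sum_{w\text{ crosses }[x,y]}\|s_w-1\|.$$
Continuity follows by dominated convergence. The cocycle identity holds for finitely many chords because their dual graph is a tree, and it passes to the limit.

In (2), $p$ and $p^{-1}$ are bounded, so $(S_w)$ is summable. Take a finite set $J$ of rays crossing $[x,y]$. Then $p(y)p(x)^{-1}$ is the product of the $S_w^{\pm1}$, $w\in J$, with inserted factors $p(y_i)p(x_i)^{-1}$ coming from the segments $[x_i,y_i]$ between these rays. The distances of the inserted factors to $1$ add up to at most $C\sum_{w\notin J}\|s_w-1\|$. Now let $J$ increase. The converse is symmetric.
\end{proof}

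\section{Partial abelianization of framed local systems}\label{sec:ab}

\subsection{Groups and flags}\label{sec:groups}

Let $G$ be an open subgroup of the group of real points of a connected linear algebraic group. We fix the derivative $H\in\mf g$ of a non-central real cocharacter, and an element $\omega\in G$ with $\Ad(\omega)H=-H$. Let $\mf u^+$ and $\mf u^-$ be the sums of the positive and of the negative eigenspaces of $\ad H$. Put
$$U^\pm=\exp\mf u^\pm,\qquad L=Z_G(H),\qquad P^\pm=LU^\pm,\qquad \hat L=L\sqcup L\omega .$$
The multiplication $U^-\times L\times U^+\to G$ is an open embedding with dense image \cite[\S2.1]{CGP}. This setting includes every reductive group with a self-opposite parabolic subgroup. It also includes $\GL_k(A)$ for $A$ finite dimensional, with $H=\diag(k-1,k-3,\dots,1-k)$.

Let $\F=G/P^+$, with base flags $f^+=P^+$ and $f^-=\omega P^+$. Pairs in the orbit $G\cdot(f^+,f^-)\cong G/L$ are called \emph{transverse}. The group $U^\pm$ acts simply transitively on the flags transverse to $f^\pm$. Let $U_*=U^+\cap U^-L\omega U^-$; this is the set of $u\in U^+$ such that $uf^-$ is transverse to $f^-$. Every $u\in U_*$ has a unique and continuous decomposition
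$$u=v\,\mu(u)\,v',\qquad v,v'\in U^-,\quad\mu(u)\in L\omega .$$
The map $\mu$ commutes with conjugation by $L$.

\subsection{Framings and spectral data}

We trivialize a $G$-local system over $\tilde S$ and denote its holonomy by $\rho\colon\Gamma\to G$.

\begin{df}
A \emph{$\lambda$-framing} is a continuous $\rho$-equivariant map $\zeta=(\zeta^+,\zeta^-)\colon\Lambda\to G/L\subset\F^2$ such that $\zeta^\pm(\bar\ell)=\zeta^\mp(\ell)$, and such that $\zeta^+$ agrees on two sides of a triangle oriented towards their common vertex. A \emph{frame} of $\ell$ is an element $p\in G$ with $p(f^+,f^-)=\zeta(\ell)$.
\end{df}

The subspaces $\Ad(p)\mf u^\pm$ form subbundles $\U^\pm$ of the adjoint bundle over the set of unit vectors tangent to $\lambda$. They are parallel along the leaves.

\begin{df}\label{datum}
A \emph{spectral datum} consists of the following.
\begin{enumerate}
\item A flat principal $\hat L$-bundle $\E$ over $S\bs B$, with an identification $\E/L=\Sigma\bs B$. Thus each $e\in\E_x$ orients $\ell(x)$, and $\E$ is an $L$-local system on $\Sigma\bs B$.
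\item For each ray $w$, a \emph{Stokes factor} $s_w\colon\E|_w\to G$. It is constant on parallel sections, it satisfies $s_w(eh)=h^{-1}s_w(e)h$ for $h\in\hat L$, and $s_w(e)\in U^+$ if $e$ points outward.
\end{enumerate}
We require the \emph{triangle relation}: if $e$ is transported clockwise once around a center, crosses $w_1,w_2,w_3$ and comes back as $eh$, then
$$h=s_{w_1}(e)\,s_{w_2}(e)\,s_{w_3}(e).$$
\end{df}

For a spectral datum we put $\U^\pm=\E\times_L\mf u^\pm$.

Suppose that $e$ starts in a sector and orients its side so that the triangle lies on the right. Write $s_i=s_{w_i}(e)$. Then $s_1,s_3\in U^+$, $s_2\in U^-$ and $h\in L\omega$. The triangle relation becomes
\begin{equation}\label{tri}
s_1=(hs_3^{-1}h^{-1})\,h\,s_2^{-1}.
\end{equation}
So it says exactly that $s_1\in U_*$ and $h=\mu(s_1)$, and it determines $s_2$ and $s_3$ from $s_1$.

\begin{rem}\label{gl2}
For $G=\GL_2(A)$ we have $\mu\sm{1&a\\0&1}=\sm{0&a\\-a^{-1}&0}$. So $\mu$ is a bijection onto the antidiagonal matrices of square $-1$, and the Stokes factors are determined by $\E$. A spectral datum is then an $A^\times$-local system on $\Sigma\bs B$ with monodromy $-1$ around each ramification point. Tensoring with a spin structure of $S$ turns it into a twisted local system on $\Sigma$ in the sense of \cite{KR}.
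\end{rem}

\begin{df}
A framed local system, or a spectral datum, is \emph{contracting} if the parallel transport in $\U^+$ along every positively oriented leaf segment of length $t$ in $S_0$ has norm at most $Ce^{-ct}$.
\end{df}

This depends neither on $S_0$ nor on the continuous norm used. Reversing the leaves shows that $\U^-$ is then contracted in negative time. The condition is equivalent to the norm being less than $1/2$ on all segments of some fixed length. It is therefore open, with locally uniform constants.

Fix a point $x_0$ in a sector and an orientation of $\ell_0=\ell(x_0)$. Let $\X$ be the space of pairs $(\rho,\zeta)$ with $\zeta(\ell_0)=(f^+,f^-)$, with the compact-open topology. Let $\Y$ be the space of spectral data with a marked point of $\E_{x_0}$ inducing the orientation of $\ell_0$, up to isomorphism. We topologize $\Y$ by the holonomy $\eta\colon\pi_1(S\bs B)\to\hat L$ and the Stokes factors. Denote the contracting loci by $\X^c$ and $\Y^c$. The moduli spaces in Theorem~\ref{A} are $\X^c/L$ and $\Y^c/L$.

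\subsection{Non-abelianization}

Let $(\E,s)$ be a contracting spectral datum, and let $e$ be a parallel section of $\E$ over a small disk $\Delta$. Only finitely many rays that go to cusps meet $\Delta$. Along any other ray $w$, the logarithm of the Stokes factor is a parallel section of $\U^+$ for the outward orientation, and $w$ is asymptotic to a leaf across a sector. Hence $\|s_w(e)-1\|\leq Ce^{-cr_w}$. By Lemma~\ref{count}(1), the family $(s_w(e))$ is summable.

We define a sheaf of $G$-torsors on $S\bs B$. Its sections over $\Delta$ are the maps
$$\Delta\bs\tilde\W\ni x\longmapsto e(x)p(x)^{-1}\in\E_x\times_{\hat L}G,\qquad\text{where } p(y)=p(x)\,\Pi_{s(e)}(x,y).$$
This does not depend on $e$, and it is compatible with passing to smaller disks. By Lemma~\ref{prod}(1), the sheaf is locally constant. By the triangle relation, it has trivial monodromy around $B$. It therefore extends to a $G$-local system on $S$.

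Trivialize this local system over $\tilde S$. Every $e\in\E_x$ with $x\notin\tilde\W$ then becomes an element $p\in G$, and we put $\zeta(\ell(x))=p(f^+,f^-)$, with $\ell(x)$ oriented by $e$. This is well defined because leaves and sectors cross no ray. It is continuous by Lemma~\ref{prod}(1). Two sides of a triangle have the same flag at their common vertex, because $U^+$ fixes $f^+$. Over $\lambda$, the identification of $\E$ with the bundle of frames is continuous and parallel along the leaves. So $\zeta$ is a contracting framing.

\subsection{Partial abelianization}

Conversely, let $(\rho,\zeta)$ be contracting.

\begin{lem}\label{holder}
Let $\ell,\ell'\in\Lambda$ have $\delta$-close unit tangent vectors in a given compact set, with $\delta$ small. Then $\zeta(\ell')=h\zeta(\ell)$ for some $h\in G$ with $\|h-1\|\leq C\delta^c$.
\end{lem}

\begin{proof}
We may assume that $\ell\neq\ell'$ and that the compact set lies in $\tilde S_0$. By uniform continuity there is $\epsilon>0$ with the following property. Whenever two leaves have $\epsilon$-close tangent vectors over $S_0$, we have
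$$\zeta^+(\ell')=\exp(Y)\zeta^+(\ell),\qquad\zeta^-(\ell')=\exp(X)\zeta^-(\ell),$$
where $Y\in\U^-$ and $X\in\U^+$ have norm at most $1$ there. We also take $\epsilon$ so small that distinct leaves are never $\epsilon$-close on $\partial\tilde S_0$.

The sections $X$ and $Y$ depend only on the two leaves, so they are parallel along $\ell$. The given leaves stay $\epsilon$-close, hence in $\tilde S_0$, for times $|t|\leq T=\log(1/\delta)-C$. Apply the contraction to $X$ from time $-T$ and to $Y$ from time $T$. At time $0$, both have norm at most $Ce^{-cT}$.
\end{proof}

Let $w$ be a ray of $\tilde\W$. Let $\ell$ and $\ell'$ be the sides on its left and on its right, oriented towards their common vertex, and let $p$ be a frame of $\ell$. There is a unique $S_w\in pU^+p^{-1}$ with $S_w\zeta(\ell)=\zeta(\ell')$. Its logarithm is a parallel section of $\U^+$ along $\ell$. By equivariance, the norms of these sections near the centers are bounded. As before, the rays meeting a small disk $\Delta$ satisfy $\|S_w-1\|\leq Ce^{-cr_w}$, so $(S_w)$ is summable.

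\begin{lem}\label{slither}
For $x,y\in\Delta\bs\tilde\W$ and coherent orientations, $\Pi'_S(y,x)\,\zeta(\ell(x))=\zeta(\ell(y))$.
\end{lem}

\begin{proof}
Let $w_1,\dots,w_k$ be the rays of depth at most $R$ crossing $[x,y]$. Then $k\leq C(R+1)$. Apply Lemmas~\ref{count}(2) and~\ref{holder} to the segments between them. This gives
$$\zeta(\ell(y))=h_kS_{w_k}^{\pm1}h_{k-1}\cdots h_1S_{w_1}^{\pm1}h_0\,\zeta(\ell(x)),\qquad\|h_i-1\|\leq Ce^{-cR}.$$
Deleting the $h_i$ changes the product by at most $C(R+1)e^{-cR}$. Let $R\to\infty$.
\end{proof}

For $x\notin\tilde\W$, let $\E_x$ be the $\hat L$-torsor of frames of the two orientations of $\ell(x)$. Declare the maps $p$ with $p(x)\in\E_x$ and $p(y)=\Pi'_S(y,x)p(x)$ to be the parallel sections over $\Delta$. By Lemmas~\ref{prod}(1) and~\ref{slither}, this defines a $\Gamma$-equivariant flat $\hat L$-bundle on $\tilde S\bs\tilde B$, and so a flat bundle $\E$ on $S\bs B$. Put $s_w(p)=p^{-1}S_wp$.

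The transport around a center sends $p$ to $S_{w_3}S_{w_2}S_{w_1}p=ps_1s_2s_3$, which is the triangle relation. Over $\lambda$, the bundle $\E$ is continuously identified with the bundle of frames, compatibly with transport along the leaves. So $(\E,s)$ is a contracting spectral datum. We call it the \emph{partial abelianization} of $(\rho,\zeta)$.

\begin{proof}[Proof of Theorem~\ref{A}]
The two constructions are inverse to each other by Lemma~\ref{prod}(2). They give $L$-equivariant maps between $\X^c$ and $\Y^c$. Each Stokes factor depends continuously on the input. The contraction constants are locally uniform, so the products converge locally uniformly in the input and uniformly in $x,y\in\Delta\bs\tilde\W$. Every holonomy is a finite composition of such products. Hence both maps are continuous.
\end{proof}

\subsection{Topology of the moduli space for closed surfaces}

From now on, $S$ is closed of genus $g$, so that $n=4g-4$.

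\begin{lem}\label{unique}
A local system on $S$ has at most one contracting $\lambda$-framing.
\end{lem}

\begin{proof}
Let $\ell\in\Lambda$. Choose $t_k\to+\infty$ and $\gamma_k\in\Gamma$ such that $\gamma_k^{-1}\dot\ell(t_k)$ converges to a vector tangent to a leaf $\ell_\infty$. Let $p$ be a frame of $\ell$, and let $p_k$ be convergent frames of $\gamma_k^{-1}\ell$. Then $\rho(\gamma_k)=pl_kp_k^{-1}$ with $l_k\in L$, and contraction gives $\Ad(l_k)|_{\mf u^-}\to0$. Therefore $\rho(\gamma_k)F\to\zeta^+(\ell)$ for every flag $F$ transverse to $\zeta^-(\ell_\infty)$. Such flags form a dense open set, and the $\gamma_k$ do not depend on $\zeta$. So $\zeta^+(\ell)$ is determined by $\rho$.
\end{proof}

\begin{prop}\label{model}
There is an $L$-equivariant homeomorphism
$$\Y\cong\Bigl\{(a_i,b_i,u_j)\in L^{2g}\times U_*^n\Bigm|\prod_{i=1}^g[a_i,b_i]=\mu(u_1)\cdots\mu(u_n)\Bigr\}.$$
\end{prop}

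\begin{proof}
Let $\varepsilon\colon\pi_1(S\bs B)\to\{\pm1\}$ be the monodromy of $\Sigma$. Choose standard generators with $\prod[\alpha_i,\beta_i]=\gamma_1\cdots\gamma_n$, where $\gamma_j$ turns clockwise around the $j$-th center. Pushing a point of $B$ along a loop changes $\varepsilon$ by the Poincar\'e dual of that loop. So we may assume $\varepsilon(\alpha_i)=\varepsilon(\beta_i)=1$.

Transport the marked point of $\E$ along the tail of $\gamma_j$ to a sector of the $j$-th triangle. After adding a turn around the center if necessary, the triangle lies on the right. Let $u_j$ be the first Stokes factor, and put $a_i=\eta(\alpha_i)$ and $b_i=\eta(\beta_i)$. By \eqref{tri}, these parameters determine the datum, and the only conditions are $u_j\in U_*$ and $\eta(\gamma_j)=\mu(u_j)$.
\end{proof}

The next proposition shows that the contraction condition does not affect the topology.

\begin{prop}\label{scale}
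If $\lambda$ has finitely many leaves, there is an $L$-equivariant homeomorphism $\Y\to\Y^c$. It only multiplies the $a_i,b_i$ and conjugates the $u_j$ by elements of $\exp(\R H)$.
\end{prop}

\begin{proof}
Represent each oriented closed leaf by a based loop $\gamma$, with a tail chosen so that the marked point induces the given orientation. All other leaves spiral onto closed leaves at both ends. So a datum is contracting if and only if $\Ad\eta(\gamma)|_{\mf u^+}$ has spectral radius less than $1$ for each of these finitely many $\gamma$.

Abelianize a lift to $\SL_2(\R)$ of the holonomy of the hyperbolic metric. Up to sign, the resulting holonomy is $\gamma\mapsto\diag(e^{-\delta(\gamma)},e^{\delta(\gamma)})\,\omega^{(1-\varepsilon(\gamma))/2}$. The function $\delta$ satisfies $\delta(\gamma\gamma')=\delta(\gamma)+\varepsilon(\gamma)\delta(\gamma')$, and it is positive on the oriented closed leaves.

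Returning to $G$, define a flow $y\mapsto t\cdot y$ on $\Y$ by
$$\eta(\gamma)\mapsto e^{-t\delta(\gamma)H}\eta(\gamma),\qquad u_j\mapsto e^{-t\delta(\gamma_j)H/2}\,u_j\,e^{t\delta(\gamma_j)H/2}.$$
The new $\eta$ is a homomorphism, the relations $\eta(\gamma_j)=\mu(u_j)$ are preserved, and the flow commutes with $L$. Let $\mf g_k$ be the $k$-eigenspace of $\ad H$, and let $\operatorname{sr}$ denote the spectral radius. Put
$$\kappa(y)=\max_{\gamma,\ k>0}\ \frac{\log\operatorname{sr}\bigl(\Ad\eta(\gamma)|_{\mf g_k}\bigr)}{k\,\delta(\gamma)},$$
where $\gamma$ runs over the oriented closed leaves. This function is continuous and $L$-invariant. It satisfies $\kappa(t\cdot y)=\kappa(y)-t$ and $\Y^c=\{\kappa<0\}$. The required homeomorphism is $y\mapsto(\kappa(y)+e^{-\kappa(y)})\cdot y$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}]
Since $n$ is even, there is a $\{\pm1\}$-local system on $\Sigma\bs B$ with monodromy $-1$ around every ramification point. By Remark~\ref{gl2}, tensoring with it identifies $\Y/L$ with $\Hom(\pi_1(\Sigma),A^\times)/A^\times$. Now apply Theorem~\ref{A} and Proposition~\ref{scale}.
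\end{proof}

\section{Positive local systems}\label{sec:pos}

\subsection{Positive structures}

Let $G$ be reductive with a $\Theta$-positive structure \cite{GW}, and let $P^+$ be the associated parabolic subgroup. We follow the conventions of \cite{GRW} and fix a positive semigroup $N\subset U^+$; the other choices differ from it by automorphisms of $\mf g$. We use two facts from \cite{GW}:
\begin{itemize}
\item the semigroup $N$ is a connected component of $U_*$;
\item the $\Theta$-principal homomorphism $\phi\colon\SL_2(\R)\to G$ sends $\sm{1&t\\0&1}$ into $N$ for all $t>0$.
\end{itemize}
We take $H=d\phi\sm{1&0\\0&-1}$ and $\omega=\phi\sm{0&1\\-1&0}$. Let $L_0$ be the normalizer of $N$ in $L$; it contains the identity component of $L$ and $\omega^2$. Put $N^-=\omega^{-1}N^{-1}\omega$ and
$$D_k=\{(u_1f^-,\,u_1u_2f^-,\dots,u_1\cdots u_kf^-)\mid u_i\in N\},\qquad D=D_1.$$
A tuple of flags is \emph{positive} if it is a $G$-translate of $(f^+,f^-,F_1,\dots,F_k)$ with $(F_1,\dots,F_k)\in D_k$.

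\begin{lem}\label{diamond}
\begin{enumerate}
\item The set $D_k$ is a connected component of the set of $(F_i)$ such that $f^+,f^-,F_1,\dots,F_k$ are pairwise transverse. Moreover,
$$D_k=\{(v_1\cdots v_kf^+,\dots,v_1v_2f^+,\,v_1f^+)\mid v_i\in N^-\}.$$
\item Positivity is open and closed among pairwise transverse tuples. For $k\geq3$, every element of $D_k$ is a positive tuple.
\item The element $\omega$ normalizes $L_0$. The semigroup $\{p\in G\mid pD_k\subset D_k\}$ is closed and contains $N$, $N^-$ and $L_0$.
\item If $s_1\in N$ in \eqref{tri}, then $h\in L_0\omega$, $\omega^{-1}s_2\omega\in N$ and $s_3\in N$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Since $N$ is a semigroup and a component of $U_*$, the set $D_k$ is connected, and it is open and closed in the stated set. The same holds for the set defined with $N^-$. Both contain the increasing $k$-tuples of the arc $(0,\infty)$ in the circle $\phi(\SL_2(\R))f^+\cong\R\mathbb P^1$. So they coincide.

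(2) The first claim follows from (1). The second follows because $D_k$ is connected and contains a cyclically ordered tuple of this circle.

(3) By (1), $L_0$ is the stabilizer of $D$ in $L$, and hence also the normalizer of $N^-$. So $\omega$ normalizes $L_0$. The two descriptions of $D_k$ show that $N$, $N^-$ and $L_0$ map it into itself. Suppose $p_iD_k\subset D_k$ and $p_i\to p$, and let $F\in D_k$. Since $D_k$ is open, $p_i^{-1}pF\in D_k$ for large $i$. Hence $pF\in p_iD_k\subset D_k$.

(4) The triangle relation is cyclically symmetric, so $\omega^{-1}s_2\omega$ and $s_3$ lie in $U_*$. For $s_1=\phi\sm{1&1\\0&1}$ we have $h=\omega$ and $\omega^{-1}s_2\omega=s_3=s_1$. The claim follows because $N$ is connected.
\end{proof}

A representation $\rho\colon\Gamma\to G$ is \emph{positive} if there is a continuous equivariant map $\xi\colon\partial\tilde S\to\F$ that sends counterclockwise tuples to positive tuples. We let $\Pos(S,G)$ be the quotient by $G$ of the set of positive representations.

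We use the following theorem \cite[Theorem~A]{GLW}. If a positive equivariant map is given on some non-empty invariant subset of $\partial\tilde S$, then $\rho$ is $P^+$-Anosov, and the map extends to the Anosov boundary map. By Lemma~\ref{diamond}(2), $\rho$ is then positive. The boundary map depends continuously on $\rho$ \cite{GW12}, and it restricts to a contracting $\lambda$-framing.

\subsection{Positivity of spectral data}

In the coordinates of Proposition~\ref{model}, let $\Y_+\subset\Y$ be defined by $a_i,b_i\in L_0$ and $u_j\in N$. By Lemma~\ref{diamond}(4), this means the following. The marked point lies in a parallel reduction $\E_+\subset\E$ to $L_0\sqcup L_0\omega$, and $s_w(e)\in N$ for every $e\in\E_+$ pointing outward.

\begin{teo}\label{positive}
For every maximal lamination $\lambda$, partial abelianization is a homeomorphism
$$\Pos(S,G)\to(\Y_+\cap\Y^c)/L_0.$$
\end{teo}

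For $\ell\in\Lambda$, let $I(\ell)\subset\partial\tilde S$ be the open arc on the right of $\ell$. We order it from the backward to the forward endpoint of $\ell$.

\begin{proof}
\emph{Positive representations have positive data.}
Let $\rho$ be positive. Call a frame $p$ of $\ell$ \emph{positive} if $p^{-1}\xi(I(\ell))\subset D$. The positive frames of $\ell$ form an $L_0$-torsor that varies continuously with $\ell$. Positivity of quadruples has two consequences:
\begin{itemize}
\item If $p$ is positive for $\ell$, then $p^{-1}\xi(I(\bar\ell))\subset N^{-1}f^-=\omega D$. So $p\omega$ is positive for $\bar\ell$.
\item If $p$ is a positive frame of the left side of a ray $w$, oriented outward, then $p^{-1}S_wp\in N$, and $S_wp$ is a positive frame of the right side.
\end{itemize}
Let $p$ be a parallel section of $\E$ over a small disk. The class of $p(x)$ in $L_0\backslash L$, measured from the positive frames, is locally constant off $\tilde\W$ by Lemma~\ref{prod}(1). It is also the same on both sides of each ray. Hence it is constant. So the positive frames form a parallel reduction $\E_+$ with positive Stokes factors. Conjugate $\rho$ so that $1$ is a positive frame of $\ell_0$. This is possible uniquely up to $L_0$, and it gives a point of $\Y_+\cap\Y^c$.

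\emph{Positive data give positive representations.}
Let $(\rho,\zeta)$ be the non-abelianization of a point of $\Y_+\cap\Y^c$. For $\ell\in\Lambda$, let $p_\ell$ be a frame coming from $\E_+$. Put $D_k(\ell)=p_\ell D_k$ and $D(\ell)=p_\ell D$. These sets do not depend on the choice of $p_\ell$, and they are equivariant.

\emph{Step 1: if $I(\ell')\subset I(\ell)$, then $D_k(\ell')\subset D_k(\ell)$.}
Join $\ell$ to $\ell'$ by a path that crosses, in each separating triangle, only the ray between the two separating sides. Transport a frame in $\E_+$ along it. Every ray is crossed from left to right with respect to this frame. It contributes a factor in $N$ if it points forward, and a factor in $N^-$ if it points backward. So $p_\ell^{-1}p_{\ell'}$ is a limit of products of elements of $N$, $N^-$ and $L_0$. Apply Lemma~\ref{diamond}(3).

\emph{Step 2: let $\ell$ be a side of a triangle lying on its right, and let $\ell_1,\ell_2$ be the other sides, with $I(\ell_1)<I(\ell_2)$ in $I(\ell)$. Then $D_j(\ell_1)\times D_k(\ell_2)\subset D_{j+k}(\ell)$.}
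We may assume $p_\ell=1$, $p_{\ell_1}=v\in N^-$ and $p_{\ell_2}=u\in N$, with $vf^+=uf^-$. Let $F\in vD_j$. By the second description of $D_{j+1}$, we have $(F,vf^+)\in D_{j+1}$. By the first description, this tuple equals $(u_1f^-,\dots,u_1\cdots u_{j+1}f^-)$ with $u_i\in N$ and $u_1\cdots u_{j+1}=u$. Hence $(F,F')\in D_{j+k}$ for all $F'\in uD_k$.

\emph{Step 3: if $I(\ell_1)<\dots<I(\ell_k)$ are disjoint arcs in $I(\ell)$, then $\prod_iD(\ell_i)\subset D_k(\ell)$.}
We use induction on $k$; the case $k=1$ is Step 1. Let $k\geq2$. Among the arcs $I(\ell')\subset I(\ell)$ that contain all the $I(\ell_i)$, there is a smallest one, since $\tilde\lambda$ is closed. By minimality, its leaf $\ell'$ is not a limit of leaves on its right. So $\ell'$ bounds a triangle on its right. Again by minimality, the other two sides of this triangle split the $\ell_i$ into two non-empty groups. Apply the induction hypothesis, then Step 2, then Step 1.

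\emph{Step 4: if $\overline{I(\ell')}\subset I(\ell)$, then $\overline{D(\ell')}\subset D(\ell)$.}
Assume $p_\ell=1$. Every open arc contains a $\Gamma$-translate of $I(\ell)$. So by Step 3 there are flags $F_\pm$ with $(F_-,F,F_+)\in D_3$ for all $F\in D(\ell')$. Write $F_-=u_1f^-$ and $F=u_1u_2f^-$. If $u\in U^+$ is so close to $1$ that $u^{-1}u_1\in N$, then $u^{-1}u_1u_2\in N$. Thus every point of $D(\ell')$ is transverse to every point of a fixed neighborhood of $f^-$.

A point of $\overline{D(\ell')}$ can be moved into $D(\ell')$ by elements of $G$ arbitrarily close to $1$. It is therefore transverse to $f^-$. The same argument with $F_+$ and $N^-$ shows that it is transverse to $f^+$. It also lies in $\overline D$, so it lies in $D$ by Lemma~\ref{diamond}(1).

\emph{Step 5: the boundary map.}
Let $z\in\partial\tilde S$ be the endpoint of a geodesic ray that is dense in the unit tangent bundle of $S$. Its stabilizer in $\Gamma$ is trivial. The ray crosses $\tilde\lambda$ almost orthogonally at arbitrarily late times, so $z$ has a basis of neighborhoods of the form $I(\ell)$. By Step 4 and the compactness of $\F$, there is a flag $\xi(z)$ that lies in $D(\ell)$ whenever $z\in I(\ell)$. Put $\xi(\gamma z)=\rho(\gamma)\xi(z)$.

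Let $z_1,\dots,z_k\in\Gamma z$ be in counterclockwise order. Choose disjoint arcs $I(\ell_i)\ni z_i$, and an arc $I(\ell)$ containing them in this order; for the latter, take $I(\bar\ell)$ between the last and the first arc. By Step 3 and Lemma~\ref{diamond}(2), the tuple $(\xi(z_1),\dots,\xi(z_k))$ is positive. Hence $\rho$ is positive.

By Lemma~\ref{unique}, $\zeta$ is the framing given by the boundary map of $\rho$. By Step 5, the frames in $\E_+$ are its positive frames. So the two constructions are inverse to each other. They are continuous by Theorem~\ref{A} and the continuity of the boundary map.
\end{proof}

\subsection{Topology of the moduli space of positive local systems}

\begin{proof}[Proof of Theorem~\ref{C}]
Choose $\lambda$ with finitely many leaves. Since $\exp(\R H)\subset L_0$, the homeomorphism of Proposition~\ref{scale} maps $\Y_+$ onto $\Y_+\cap\Y^c$. Theorem~\ref{positive} then gives $\Pos(S,G)\cong\Y_+/L_0$.

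For $\Sp_2(A,\sigma)$, the positive representations are the maximal ones \cite{BIW,GW}. Here $L_0=\{\diag(a,\sigma(a)^{-1})\mid a\in A^\times\}$ and $N=\{\sm{1&s\\0&1}\mid s\in A^\sigma_+\}$. By Remark~\ref{gl2},
$$\mu\sm{1&s\\0&1}\,\mu\sm{1&s'\\0&1}=-\diag(ss'^{-1},s^{-1}s').$$
The signs cancel because $n/2$ is even.
\end{proof}

\section{Positive local systems and Cayley components}\label{sec:cay}

\subsection{Splitting off the center}

Let $G$ be simple, and let $\mf a_\Theta$ be the split center of the Lie algebra $\mf l$ of $L$. We recall further facts from \cite{GW}; see also \cite[\S2.3]{GRW}.
\begin{enumerate}
\item[(a)] For $\alpha\in\Theta$, the $\mf a_\Theta$-weight space $\mf u_\alpha$ is abelian and contains an open $L_0$-invariant convex cone $c_\alpha$. At most one of these spaces has dimension greater than one. We denote the corresponding root by $\beta$.
\item[(b)] There are $\mf{sl}_2$-triples $(E_\alpha,H_\alpha,F_\alpha)$, with $E_\alpha\in c_\alpha$ and $H_\alpha\in\mf a_\Theta$, that are Chevalley generators of a split subalgebra $\mf h_\Theta$. Its Cartan subalgebra is $\mf a_\Theta$, its simple roots are $\Theta$, and $\phi$ is its principal $\SL_2$.
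\item[(c)] The group $L_0$ acts transitively on $\prod_{\alpha}c_\alpha$. The stabilizer $K$ of $(E_\alpha)$ is a maximal compact subgroup of $L_0$.
\item[(d)] Let $(\alpha_1,\dots,\alpha_\nu)$ be a reduced word for the longest element of the Weyl group of $\mf h_\Theta$. Then $(x_j)\mapsto\exp x_1\cdots\exp x_\nu$ is a homeomorphism $\prod_jc_{\alpha_j}\to N$.
\end{enumerate}

Write $L_0=\exp(\mf a_\Theta)\times M$, where $M$ is the common kernel of the characters $|\det\Ad|_{\mf u_\alpha}|$. Then $M=K\exp\mf m$ is a Cartan decomposition; let $\tau$ be the Cartan involution. Let $m$ be the number of occurrences of $\beta$ in the reduced word. It equals $0$ for split groups with $\Theta$ the set of all simple roots, $1$ for the other Hermitian cases, $p-1$ for $\SO(p,q)$ with $p<q$, and $3$ for the exceptional family.

Let $\mathcal R\cong M/K$ be the $M$-conjugacy class of $\tau$ in $M\rtimes\mathbb Z/2$. Its elements act on $M/K$ as the point reflections. Put
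$$\mathcal C=\Bigl\{(a_i,b_i,r_k)\in M^{2g}\times\mathcal R^{mn}\Bigm|\prod_{i=1}^g[a_i,b_i]=r_1\cdots r_{mn}\Bigr\}.$$
This is a space of representations of the orbifold group of $S$ with $mn$ cone points of order two.

\begin{teo}\label{split}
The space $\Pos(S,G)$ is homeomorphic to $\R^{(2g-2)\dim\mf h_\Theta}\times\mathcal C/M$.
\end{teo}

\begin{proof}
We compute $\mu$ in the coordinates (d). Put $\omega_\alpha=\exp\frac\pi2(E_\alpha-F_\alpha)$.

\emph{The action of $\omega_\alpha$ on $M$.}
If $\alpha\neq\beta$, then $M$ acts trivially on the line $\mf u_\alpha$, so it commutes with $\omega_\alpha$. The group $K$ commutes with $\omega_\beta$. Since $\mf u_{\pm\beta}$ are abelian, $\mf u_{-\beta}\oplus\mf l\oplus\mf u_\beta$ is a sum of trivial and adjoint modules for the $\mf{sl}_2$ attached to $\beta$. Hence $\omega_\beta$ acts as $-1$ on the Killing-orthogonal complement in $\mf l$ of the centralizer of $E_\beta$. By (c), this centralizer is $\mf k\oplus(\mf a_\Theta\cap\ker\beta)$, so its complement contains $\mf m$. Thus conjugation by $\omega_\beta$ induces $\tau$ on $M$.

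\emph{One factor.}
By (c), every $x\in c_\alpha$ can be written as $x=e^t\Ad(h)E_\alpha$ with $t\in\R$ and $h\in M$. The number $t$ is unique. For $\alpha=\beta$ the class $hK$ is unique, and otherwise we take $h=1$. In $\SL_2(\R)$ we have $\exp E_\alpha=\exp(F_\alpha)\,\omega_\alpha\exp(F_\alpha)$. Conjugating by $e^{tH_\alpha/2}h$ gives
$$\exp x\in U^-\omega(x)U^-,\qquad\text{where }\ \omega(x)=e^{tH_\alpha}\,h\tau(h)^{-1}\,\omega_\alpha .$$

\emph{Products.}
We claim that
\begin{equation}\label{mu}
\mu(\exp x_1\cdots\exp x_\nu)=\omega(x_1)\cdots\omega(x_\nu).
\end{equation}
Write $U^-=\exp(\mf u_{-\alpha_j})U'$, where $U'$ corresponds to the other negative weights of $\mf a_\Theta$. Put $o=\omega(x_1)\cdots\omega(x_{j-1})$. Since the word is reduced, $o\exp(\mf u_{-\alpha_j})o^{-1}\subset U^-$. Since the reflection in $\alpha_j$ permutes the other negative weights, $\omega(x_j)^{-1}U'\omega(x_j)\subset U^-$. So $oU^-\omega(x_j)\subset U^-o\,\omega(x_j)U^-$, and \eqref{mu} follows by induction.

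\emph{The relation.}
The parameters $u_1,\dots,u_n\in N$ amount to $\nu n$ real numbers $t_j$ and $mn$ elements $r_k=h_k\tau h_k^{-1}\in\mathcal R$. In the product $\mu(u_1)\cdots\mu(u_n)$, move all the $\omega_\alpha$ to the right. They multiply to $(\omega_{\alpha_1}\cdots\omega_{\alpha_\nu})^n$. This equals $1$: the square of $\omega_{\alpha_1}\cdots\omega_{\alpha_\nu}$ lies in the elementary abelian $2$-group generated by the $\omega_\alpha^2$, and $4$ divides $n$. We obtain
$$\mu(u_1)\cdots\mu(u_n)=\exp\Bigl(\sum_jt_jv_j\Bigr)\cdot r_1\cdots r_{mn}.$$
Here the $v_j\in\mf a_\Theta$ are fixed coroots of $\mf h_\Theta$. The first $\nu$ of them are the positive coroots, so the $v_j$ span $\mf a_\Theta$.

The commutators $[a_i,b_i]$ depend only on the $M$-components of $a_i$ and $b_i$. So the relation defining $\Y_+$ splits into the relation defining $\mathcal C$ and the linear equation $\sum t_jv_j=0$. Hence $\Y_+\cong V\times\mathcal C$, where $V$ is a vector space of dimension $\nu n+(2g-1)|\Theta|$.

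The group $M$ acts only on $\mathcal C$. An element $\exp a$ with $a\in\mf a_\Theta$ acts only on $V$, by the translation $t_j\mapsto t_j+\alpha_j(a)$, and this action of $\mf a_\Theta$ is free. The quotient of $V$ is a vector space of dimension $(2g-2)(2\nu+|\Theta|)=(2g-2)\dim\mf h_\Theta$. Conclude by Theorem~\ref{C}.
\end{proof}

\subsection{The exceptional family}

Let $G$ be as in Theorem~\ref{D}. Then $\mf h_\Theta$ has type $G_2$ and $m=3$. The Lie algebra of $M$ is $\mf{sl}_3(\R)$, $\mf{sl}_3(\CC)$, $\mf{su}^*_6$ or $\mf e_{6(-26)}$. The group $K$ is the centralizer of $\phi$. It is connected, because the corresponding nilpotent orbit, of type $B_3$ or $D_4$, is simply connected \cite[\S8.4]{CM}. The split torus of $G_2$ permutes the four possible choices of $N$ transitively. So $\Pos(S,G)$ contains all the $\Theta$-positive representations of \cite{GLW}.

Let $X$ be a Riemann surface structure on $S$, with canonical bundle $\K$. Let $\mathcal M$ be the moduli space of polystable $\K^4$-twisted $M$-Higgs bundles on $X$. These are pairs $(E,\varphi)$, where $E$ is a holomorphic $K_\CC$-bundle and $\varphi\in H^0(E(\mf m_\CC)\otimes\K^4)$.

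The group $M$ is the semisimple factor of the Cayley group of \cite{BCGGO}: the two have the same Lie algebra and the same maximal compact subgroup. By \cite[Theorems~A and~B]{BCGGO}, the set $\mathcal P_e(G)$ is open and closed in the character variety, and
\begin{equation}\label{cayley}
\mathcal P_e(G)\cong\mathcal M\times H^0(\K^2)\times H^0(\K^6).
\end{equation}

\begin{prop}\label{nah}
The spaces $\mathcal C/M$ and $\mathcal M$ are homeomorphic.
\end{prop}

\begin{proof}
We follow the equivariant non-abelian Hodge correspondence of \cite[\S3]{ALS}, with a twist by $\tau$; compare \cite{BBG}.

Choose $q\in H^0(\K^6)$ with simple zeros; there are $3n$ of them. Let $\pi\colon Y\to X$ be the double covering $y^2=q$, with involution $\theta$. Division by $y$ identifies $\pi^*\K^4$ with the canonical bundle of $Y$. Under this identification, pulled back sections become the anti-invariant forms.

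Choose generators as in the proof of Proposition~\ref{model}. Then $\mathcal C/M$ is the moduli space of flat $M$-bundles $Q$ on $Y$ with a flat involution $\tilde\theta$ over $\theta$ such that:
\begin{itemize}
\item $\tilde\theta(ph)=\tilde\theta(p)\tau(h)$ for all $p\in Q$ and $h\in M$;
\item $\tilde\theta$ has a fixed point over each ramification point.
\end{itemize}
Let $\mathcal N$ be the moduli space of solutions $(P,\nabla,\varphi)$ of Hitchin's equations for $M$ on $Y$, together with an involution of the $K$-bundle $P$ over $\theta$. We require the involution to preserve $\nabla$, to send $\varphi$ to $-\varphi$, and to be the identity on the fibers over the ramification points. We show that $\mathcal N$ is homeomorphic to both spaces.

\emph{Flat bundles.}
The flat connection $\nabla+\varphi+\varphi^*$ defines a map $\mathcal N\to\mathcal C/M$. A point reflection fixes no point at infinity of $M/K$. So every element of $\mathcal C$ has reductive Zariski closure, and so does its restriction to $\pi_1(Y)$. By Corlette's theorem \cite{Cor}, $Q$ has harmonic metrics. They form an orbit of the automorphism group of $Q$, which is a symmetric space of non-positive curvature. The involution $\tilde\theta$ acts on it isometrically, and so has a fixed point.

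Over a ramification point, $\tilde\theta$ acts on $M/K$ as a point reflection. An invariant metric is therefore prescribed there, and $\tilde\theta$ is the identity on the corresponding fiber of the $K$-bundle. Any two harmonic metrics are at constant distance from each other, so the invariant one is unique. Hence the map is bijective.

\emph{Higgs bundles.}
A holomorphic bundle on $Y$ with an involution that is the identity over the ramification points is a pull-back $\pi^*E$. Its anti-invariant Higgs fields are the pull-backs of the $\K^4$-twisted fields on $E$.

The pair on $X$ is polystable if and only if its pull-back is. Indeed, polystability can be tested on the adjoint Higgs vector bundle \cite{GGM}. The Harder--Narasimhan filtration and the socle of the pull-back are $\theta$-invariant, so they descend; this gives one direction. For the other, average a projection onto a Higgs subbundle over $\theta$.

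By the Hitchin--Kobayashi correspondence \cite{GGM}, a polystable pull-back has metrics solving Hitchin's equations, and they form an orbit of its automorphism group. The equations are invariant under $\varphi\mapsto-\varphi$, so the same fixed point argument gives an invariant solution. Two invariant solutions differ by the exponential of a unique self-adjoint infinitesimal automorphism. This automorphism is invariant, so it descends to $X$. We obtain a bijection $\mathcal N\to\mathcal M$.

Both bijections are continuous. They are proper by Uhlenbeck compactness on $Y$, exactly as in the non-equivariant case. Hence they are homeomorphisms.
\end{proof}

\begin{prop}\label{e8}
For $G=E_{8(-24)}$, the space $\mathcal M$ is connected.
\end{prop}

\begin{proof}
Here $K_\CC$ is the complex group $F_4$, and $\mf m_\CC$ is its $26$-dimensional representation. The non-zero weights are the short roots, each with multiplicity one. The stack $\Bun$ of $F_4$-bundles on $X$ is smooth and irreducible. Let $\mathcal H$ be the stack of all pairs $(E,\varphi)$, and let $\chi$ be the Euler characteristic of $E(\mf m_\CC)\otimes\K^4$. We show that $\mathcal H$ is irreducible.

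Locally over $\Bun$, the stack $\mathcal H$ is the kernel of a map between vector bundles whose ranks differ by $\chi$. So each irreducible component has dimension at least $\dim\Bun+\chi$.

The stratum of $\Bun$ of Harder--Narasimhan type $v\neq0$ has codimension $\sum(\alpha(v)+g-1)$, where the sum is over all roots with $\alpha(v)>0$ \cite{AB}. On this stratum, $E(\mf m_\CC)$ has a filtration with semistable quotients $V$, whose slopes are the values of the weights on $v$. If the slope of $V$ is non-negative, then $h^1(V\otimes\K^4)=0$. If it is negative, then
$$h^1(V\otimes\K^4)\leq h^1(V)=-\deg V+(g-1)\operatorname{rk}V.$$
So $h^1(E(\mf m_\CC)\otimes\K^4)$ is at most the same sum taken over the short roots only. This is strictly less than the codimension, because the highest root is long. Hence the part of $\mathcal H$ over this stratum has dimension less than $\dim\Bun+\chi$.

It follows that the locus where $E$ is semistable is dense in $\mathcal H$. It is a vector bundle over an open substack of $\Bun$, so $\mathcal H$ is irreducible. The semistable pairs form an open substack of $\mathcal H$ that surjects onto $\mathcal M$.
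\end{proof}

\begin{proof}[Proof of Theorem~\ref{D}]
The group $L_0$ acts properly on $N$. By Theorem~\ref{positive}, $G$ therefore acts properly on the set of positive representations. This set is open and closed in $\Hom(\Gamma,G)$ \cite{GLW,BGLPW}. So positive representations have closed orbits, and $\Pos(S,G)$ is a subspace of the character variety.

By \cite[Theorem~7.1]{GLW}, $\mathcal P_e(G)\subset\Pos(S,G)$. Since $\mathcal P_e(G)$ is open and closed, it is a union of connected components of $\Pos(S,G)$. Theorem~\ref{split}, Proposition~\ref{nah} and \eqref{cayley} give
$$|\pi_0(\Pos(S,G))|=|\pi_0(\mathcal C/M)|=|\pi_0(\mathcal M)|=|\pi_0(\mathcal P_e(G))|.$$
This number is finite because $\mathcal C$ is semi-algebraic. Hence $\Pos(S,G)=\mathcal P_e(G)$. The statement about $E_{8(-24)}$ follows from Proposition~\ref{e8}.
\end{proof}

\begin{rem}
Together with the count of Cayley components in \cite{BCGGO}, this gives the number of components of $\Pos(S,G)$ throughout the exceptional family. It is $3$ for $F_{4(4)}$ and $1$ for $E_{8(-24)}$. For $E_{6(2)}$ and $E_{7(-5)}$, it is $1$ if the complex group is simply connected, and $3$ and $2$ respectively if it is adjoint.
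\end{rem}

\end{document}
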